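# Half-spaces determine concentration in product spaces, and a geometric characterization of Talagrand's inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results for arbitrary metric probability spaces, with universal constants. First, the concentration function of any $\ell_p$-product is determined by the sets $\{\sum_i f_i(x_i)\le s\}$. Second, Talagrand's inequality $\mathbf T_2$ is equivalent to the Poincaré inequality together with Gaussian expansion of small sets, and there is a similar criterion for every convex cost. Third, the dimension-free concentration profile of any measure is given by an explicit formula involving only one copy of the space.

## 1. Introduction

All spaces $(\Omega,d)$ are complete separable metric spaces. Sets and functions are Borel, and measures are probability measures. The letter $C$ denotes universal constants, and $\asymp$ means equality up to universal factors. Put $A_r=\{x:d(x,A)<r\}$. The concentration function of $\mu$ is
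$$\alpha_\mu(r)=\sup\{1-\mu(A_r):\ \mu(A)\ge 1/2\}.$$

We write $\mathcal T_c(\nu,\mu)$ for the optimal transport cost with cost function $c$, and $H(\nu|\mu)$ for relative entropy. Let $C_T(\mu)$ and $C_P(\mu)$ be the best constants in Talagrand's inequality $\mathbf T_2$ and in the Poincaré inequality:
$$\mathcal T_{d^2}(\nu,\mu)\le C_T\,H(\nu|\mu),\qquad \operatorname{Var}_\mu f\le C_P\int|\nabla^-f|^2d\mu .$$
Here $\nu$ is arbitrary, $f$ is bounded and Lipschitz, and $|\nabla^-f|(x)=\limsup_{y\to x}(f(x)-f(y))_+/d(x,y)$, with value $0$ at isolated points.

A *Young function* is a convex $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$ and $\varphi(1)=1$.

### 1.1 Previous results

**Transport inequalities.** The log-Sobolev inequality implies $\mathbf T_2$, which implies the Poincaré inequality [OV, BGL]. Neither implication can be reversed; see [CG] for the first. Gozlan [G1] proved that $\mathbf T_2$ is equivalent to Gaussian concentration of all powers $\mu^{\otimes n}$, uniformly in $n$. Gozlan, Roberto and Samson [GRS1, GRS2, GRS3] characterized it by modified or restricted log-Sobolev inequalities.

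These characterizations involve either all powers of the space or another entropy inequality. A geometric necessary and sufficient condition was known on the real line [G2], where it is also shown that Poincaré plus Gaussian concentration does not imply $\mathbf T_2$. For log-concave measures, the recent preprint [O] shows that subgaussian linear marginals suffice.

**Dimension-free concentration.** The Poincaré inequality gives dimension-free exponential concentration [GM]. Conversely, any nontrivial dimension-free concentration implies the Poincaré inequality [GRS4]. For rates between exponential and Gaussian, [G1] characterizes an a priori stronger "two-level" concentration property.

**Extremal sets in products.** Hamming balls are extremal in the discrete cube, and half-spaces in Gauss space. For powers of a general fixed space there are asymptotic results as $n\to\infty$ [ABS, Y]. For $\ell_1$-products, Hitczenko's decoupling inequality [H] bounds the moments of Lipschitz functions by those of sums. The methods of Marton [M] and Talagrand [T1, T2] give general upper bounds. I know of no earlier two-sided result that is uniform over the factors, their number and the radius.

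### 1.2 New results

Let $(\Omega_i,d_i,\mu_i)$, $1\le i\le n$, be arbitrary, and let $\varphi$ be a Young function. Equip $\prod\Omega_i$ with $\mu=\bigotimes\mu_i$ and the metric
$$d(x,y)=\inf\Big\{r>0:\ \sum_i\varphi\big(d_i(x_i,y_i)/r\big)\le1\Big\}.\tag{1}$$
For $\varphi(u)=u^p$ this is the $\ell_p$-product metric. A *half-space* is a set $\{x:\sum_i f_i(x_i)\le s\}$ with bounded $f_i:\Omega_i\to\mathbb R$. Define $\alpha^{\rm hs}_\mu$ like $\alpha_\mu$, but with $A$ restricted to half-spaces.

**Theorem A.** For every $r>0$,
$$\alpha^{\rm hs}_\mu(r)\le\alpha_\mu(r)\le C\,\alpha_\mu^{\rm hs}(r/C).\tag{2}$$
Moreover, put
$$k_i(r,\lambda)=\sup_\nu\Big\{\mathcal T_{\varphi(d_i/r)\wedge1}(\nu,\mu_i)-\frac{H(\nu|\mu_i)}\lambda\Big\},\qquad \Lambda(r)=\sup\Big\{\lambda>0:\sum_ik_i(r,\lambda)\le\frac14\Big\},$$
with $\sup\emptyset=0$. Then
$$C^{-1}e^{-C\Lambda(32r)}\le\alpha_\mu(r)\le2e^{-\Lambda(r/2)/2}.\tag{3}$$

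The constants do not depend on $n$, on $\varphi$ or on the spaces. Taking $p$ with $n^{1/p}\le2$ shows that (2) also holds for $\ell_\infty$-products. No moment, curvature or connectedness assumption is made.

Inequality (2) is a counterpart for product measures of the Kannan–Lovász–Simonovits principle for log-concave measures [BKL], and it holds at every level of deviation. Formula (3) reduces concentration in a product to computations in the separate factors.

Next let $(\Omega,d,\mu)$ be any space. Let $\Gamma(\mu)$ be the best constant in
$$\mu(A)\le2e^{-r^2/\Gamma}\,\mu(A_r)\qquad\text{whenever }\mu(A_r)\le1/2.\tag{4}$$

**Theorem B.** $\;C_T(\mu)\asymp C_P(\mu)+\Gamma(\mu)$.

Without the factor $\mu(A_r)$ on its right side, (4) is ordinary Gaussian concentration. Neither term in Theorem B can be dropped: consider a two-point measure and the exponential measure.

For general costs, define the *expansion exponent*
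$$E(r)=\inf\Big\{\log\frac{\mu(A_r)}{\mu(A)}:\ \mu(A)>0,\ \mu(A_r)\le\frac12\Big\}\in[0,\infty],$$
and put $Q_cf(x)=\inf_y\{f(y)+c(x,y)\}$. Fix a Young function $\varphi$ and consider three conditions.

- $(T_a)$: $\mathcal T_{\varphi(d/a)}(\nu,\mu)\le H(\nu|\mu)$ for all $\nu$.
- $(E_a)$: $E(r)\ge\varphi(r/a)$ for all $r\ge a$.
- $(V_{a,K})$: $\operatorname{Var}_\mu(Qf)\le K\int(f-Qf)\,d\mu$ for all $0\le f\le1$, where $Q=Q_{\varphi(d/a)}$.

**Theorem C.**

1. $(T_a)$ implies $(E_b)$ and $(V_{b,4})$ for every $b\ge4a$.
2. For $K\ge1$, $(E_a)$ and $(V_{a,K})$ imply $(T_{CK^2a})$.
3. If $\varphi(u)=u^2$ on $[0,1]$, then $(T_a)\Rightarrow C_P\le a^2\Rightarrow(V_{a,10})$.

Thus, for every convex cost that is quadratic near zero, the transport inequality is equivalent to Poincaré plus expansion at the rate of the cost.

Finally, give $\Omega^n$ the $\ell_2$-metric and put
$$r_\infty(t)=\inf\{r>0:\ \alpha_{\mu^{\otimes n}}(r)\le e^{-t}\text{ for all }n\},\qquad R(s)=\inf\{r>0:E(r)\ge s\}.$$

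**Theorem D.** For every $\mu$ and every $t\ge1$,
$$r_\infty(t)^2\asymp t\Big(C_P(\mu)+\sup_{1\le s\le t}\frac{R(s)^2}{s}\Big).$$

Section 7 applies these results to intermediate concentration rates and to perturbations. The constants we obtain are large, and I have not tried to optimize them.

**Method and credit.** All the theorems rest on Lemma 4, which removes the truncation from a transport inequality with a bounded cost. The local step in Theorem C is the metric Hamilton–Jacobi inequality of [GRS3, AGS], and tensorization uses Marton's coupling.

Latała and Wojtaszczyk [LW] observed that infimum-convolution inequalities imply multiplicative expansion. They proved a converse for the Cramér-transform cost of measures on $\mathbb R^n$ with regularly growing moments, using Cheeger's inequality. Their argument is the closest precedent for Theorem C. Testing product concentration on sums appears in [ABS, GRS4], and testing it on maxima is in the spirit of [BH].

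## 2. Preliminaries

A Young function is continuous and nondecreasing, and $\varphi(mu)\ge m\varphi(u)$ for $m\ge1$.

All costs on a single space have the form $c=\theta(d)$, with $\theta$ continuous and nondecreasing and $\theta(0)=0$. For bounded $f$, the function $Q_cf$ is upper semicontinuous and $\inf f\le Q_cf\le f$. Kantorovich duality [V, Theorem 5.10] gives
$$\mathcal T_c(\nu,\mu)=\sup_{f\text{ bounded}}\Big\{\int Q_cf\,d\nu-\int f\,d\mu\Big\}.\tag{5}$$
If $c\le N$, one may restrict to $0\le f\le N$: normalize $\inf f=0$ and note that $Q_c(f\wedge N)=Q_cf$. Also $Q_{c\wedge1}f=Q_cf$ when $0\le f\le1$.

The triangle inequality gives
$$\varphi\big(d(x,z)/(2a)\big)\le\varphi(d(x,y)/a)+\varphi(d(y,z)/a).$$
Hence, if $c=\varphi(d/a)$ and $c^*\le\varphi(d/(2a))$, the functions $g=Q_cf$ and $h=Q_{c^*}f$ satisfy
$$g(x)-f(y)\le c(x,y),\qquad h(x)-g(y)\le c(x,y)\qquad\text{for all }x,y.\tag{6}$$

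For $\nu=\rho\mu$ and bounded $w$ we use the standard inequalities
$$\int(\sqrt\rho-1)^2d\mu\le H(\nu|\mu)\le\int(\rho-1)^2d\mu,\qquad \int w\,d\nu\le H(\nu|\mu)+\log\int e^wd\mu.\tag{7}$$

**Marton's coupling.** Let $\mu=\bigotimes\mu_i$, let $\nu\ll\mu$, and let $c_i$ be costs on the factors. Build $(X,Y)$ one coordinate at a time. Given the past, draw $(X_i,Y_i)$ from a $c_i$-optimal coupling of $\nu_i=\nu(dx_i\,|\,X_1,\dots,X_{i-1})$ and $\mu_i$. These couplings can be chosen measurably [V, Corollary 5.22]. Then $X\sim\nu$, $Y\sim\mu$, and
$$\sum_i\mathbb E\,H(\nu_i|\mu_i)=H(\nu|\mu).$$

**Lemma 1 (Marton's argument).** Suppose $\mathcal T_{c_i}(\nu,\mu_i)\le\beta H(\nu|\mu_i)+k_i$ for all $i$ and $\nu$. Suppose also that $\sum c_i(x_i,y_i)\ge1$ whenever $d(x,y)\ge r$. Then
$$\alpha_\mu(2r)\le2\exp\Big(-\frac{1-2\sum k_i}\beta\Big).$$

*Proof.* With $c=\sum c_i$, the coupling gives $\mathcal T_c(\nu,\mu)\le\beta H(\nu|\mu)+\sum k_i$. Let $\mu(A)\ge1/2$ and let $B=(A_{2r})^c$ have positive measure. Since $A_r$ and $B_r$ are disjoint,
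$$1\le\mu(A_r^c)+\mu(B_r^c)\le\mathcal T_c(\mu(\cdot|A),\mu)+\mathcal T_c(\mu(\cdot|B),\mu)\le\beta\log\frac2{\mu(B)}+2\sum k_i.\qquad\square$$

**Lemma 2 (necessary conditions).** Suppose $\mathcal T_{\theta(d)}(\nu,\mu)\le H(\nu|\mu)$ for all $\nu$. Then
$$E(r)\ge\theta(r)/2-\log2\qquad\text{for all }r>0.$$
If $\theta(u)=u^2/b^2$ near $0$, then also $C_P\le b^2$.

*Proof.* Let $\mu(A)>0$ and $v=\mu(A_r)\le1/2$. Take
$$\nu=2v\,\mu(\cdot|A)+(1-2v)\,\mu(\cdot|A_r^c).$$
Every coupling of $\nu$ and $\mu$ moves mass at least $v$ from $A$ to $A_r^c$. Therefore
$$v\,\theta(r)\le H(\nu|\mu)\le2v\log\big(2v/\mu(A)\big),$$
which is the first claim.

The second claim is the usual linearization [OV, GRS3]. Let $f$ be bounded, Lipschitz and centered. For small $\varepsilon$, only points within distance $2\varepsilon b^2\operatorname{Lip}(f)$ matter in $Q_{\theta(d)}(2\varepsilon f)$. Hence $\varepsilon^{-2}\big(2\varepsilon f-Q_{\theta(d)}(2\varepsilon f)\big)$ is uniformly bounded, and its pointwise limsup is at most $b^2|\nabla^-f|^2$. Apply (5) and (7) with $\nu=(1+\varepsilon f)\mu$, divide by $\varepsilon^2$, and use Fatou's lemma. This gives
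$$2\operatorname{Var}_\mu f-b^2\int|\nabla^-f|^2d\mu\le\operatorname{Var}_\mu f.\qquad\square$$

**Lemma 3.** Let $u,v$ be bounded, with $\sup v-\inf v\le1$, and let $\beta\ge1$. Suppose $\int v\,d\nu-\int u\,d\mu\le\beta H(\nu|\mu)+k$ for all $\nu$. Then
$$\operatorname{Var}_\mu v\le4\beta\Big(\int(u-v)\,d\mu+k\Big).$$

*Proof.* Take $d\nu/d\mu=1+(v-\int v\,d\mu)/(2\beta)$. By (7),
$$\frac{\operatorname{Var}_\mu v}{2\beta}-\int(u-v)\,d\mu\le\frac{\operatorname{Var}_\mu v}{4\beta}+k.\qquad\square$$

## 3. Removing a truncation

The next lemma uses the truncated inequality twice, once for each inequality in (6). One use compares $\nu$ with $\mu$. The other produces a negative term, which will absorb both tails when small sets expand.

**Lemma 4.** Suppose $\mathcal T_{c\wedge1}(\nu,\mu)\le\beta H(\nu|\mu)+k$ for all $\nu$, where $\beta\ge1$. Let $f,g,h$ be bounded functions satisfying (6), and let $0$ be a $\mu$-median of $g$. Put $S=\mu(|g|>1/4)$. Then for every $\nu$,
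$$\int h\,d\nu-\int f\,d\mu\le\mathcal T_{c\wedge1}(\nu,\mu)+k-\frac S{128\beta}+\int(h-\tfrac12)_+d\nu+\int(-f-\tfrac12)_+d\mu.$$

*Proof.* Write $\bar u=\max(-\frac12,\min(u,\frac12))$. This truncation is nondecreasing and $1$-Lipschitz, and its range has length $1$. So $\bar f,\bar g,\bar h$ satisfy (6) with $c\wedge1$ in place of $c$. In particular,
$$\int\bar h\,d\nu-\int\bar g\,d\mu\le\mathcal T_{c\wedge1}(\nu,\mu).$$

A mean and a median differ by at most one standard deviation. Hence $\operatorname{Var}_\mu\bar g\ge\frac12\int\bar g^2d\mu\ge S/32$. Lemma 3, applied with $u=\bar f$ and $v=\bar g$, gives
$$\int\bar g\,d\mu-\int\bar f\,d\mu\le k-\frac S{128\beta}.$$
Add the two displayed inequalities, and use $h\le\bar h+(h-\frac12)_+$ and $\bar f\le f+(-f-\frac12)_+$. $\square$

## 4. Proofs of Theorems C and B

### Theorem C, part 1

Let $r\ge b\ge4a$. Since $\varphi(r/b)\ge1$, Lemma 2 gives
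$$E(r)\ge\tfrac12\varphi(r/a)-\log 2\ge2\varphi(r/b)-\log2\ge\varphi(r/b).$$
Also $(T_a)$ implies $(T_b)$, which gives $(V_{b,4})$ by Lemma 3 with $u=f$ and $v=Qf$.

### Theorem C, part 2

Rescale so that $a=1$, and write $H=H(\nu|\mu)$. We may assume that $H<\infty$, and we write $\nu=\rho\mu$.

*The truncated cost.* Let $0\le f\le1$. Put $v=Q_{\varphi(d)}f$, $D=\int(f-v)\,d\mu$ and $\xi=v-\int v\,d\mu$. By (7) and $(V_{1,K})$,
$$\begin{aligned}\int v\,d\nu-\int f\,d\mu&=\int\xi\big[2(\sqrt\rho-1)+(\sqrt\rho-1)^2\big]d\mu-D\\&\le2\sqrt{KDH}+H-D\le(K+1)H.\end{aligned}$$
Thus $\mathcal T_{\varphi(d)\wedge1}(\nu,\mu)\le\beta H$ with $\beta=K+1$.

*The tails.* Put $m=768\beta$, $c=\varphi(d/m)$ and $c^*=\varphi(d/(2m))$. For bounded $f$, let $g=Q_cf$ and $h=Q_{c^*}f$. Add a constant to $f$ so that $0$ is a median of $g$. Since $c\le\varphi(d)$, Lemma 4 applies with $k=0$.

For $s\ge1/2$, choose $r$ with $\varphi(r/m)=s/2$. By (6),
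$$\{h>s\}_r\subset\{g>1/4\},\qquad\{f<-s\}_r\subset\{g<-1/4\}.$$
Both sets on the right have measure at most $\min(S,1/2)$. Moreover $\varphi(r)\ge ms/2>1$, so $r>1$ and $E(r)\ge ms/2$. Consequently
$$\mu(h>s)\le Se^{-ms/2},\qquad\mu(f<-s)\le Se^{-ms/2}.$$
The second bound gives $\int(-f-\frac12)_+d\mu\le2S/m$. The first, together with (7) and $\log x\le x-1$, gives
$$\int(h-\tfrac12)_+d\nu\le H+\int_{1/2}^\infty e^{s-1/2}\mu(h>s)\,ds\le H+\frac{4S}m.$$

Since $6/m=1/(128\beta)$, the terms containing $S$ in Lemma 4 cancel. By (5), $\mathcal T_{c^*}(\nu,\mu)\le(\beta+1)H$. Convexity of $\varphi$ now gives $(T_{2m(\beta+1)})$, and $2m(\beta+1)\le CK^2$.

### Theorem C, part 3

The first implication is in Lemma 2. For the second, let $0\le f\le1$ and $u_s=Q_{d^2/(2s)}f$ for $s>0$. Each $u_s$ is bounded and Lipschitz. The map $(s,x)\mapsto u_s(x)$ is locally Lipschitz and nonincreasing in $s$. Wherever the time derivative exists, we have the Hamilton–Jacobi inequality [GRS3, AGS]
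$$\partial_su_s(x)\le-\tfrac12|\nabla^-u_s|^2(x).\tag{8}$$

Here is its short proof, which needs no compactness. We may assume that $x$ is not isolated. Let $x_j\to x$ realize $|\nabla^-u_s|(x)$. Choose $y_j$ attaining $u_s(x_j)$ up to an error $d(x,x_j)^2$. The distances $d(x,y_j)$ are bounded, so along a subsequence they converge to some $\ell$. Using $y_j$ as a competitor at $x$ gives
$$|\nabla^-u_s|(x)\le\frac\ell s,\qquad u_{s'}(x)\le u_s(x)-\frac{\ell^2}{2s}+\frac{\ell^2}{2s'}\quad(s'>s).$$
These two bounds imply (8).

Since $0\le f\le1$, only distances at most $a$ matter in $v=Q_{\varphi(d/a)}f$. Hence $v=u_{a^2/2}$. Integrating (8) and using $C_P\le a^2$, we get
$$D:=\int(f-v)\,d\mu\ge\frac1{2a^2}\int_0^{a^2/2}\operatorname{Var}_\mu u_s\,ds.$$
So $\operatorname{Var}_\mu u_s\le4D$ for some $s\le a^2/2$. As $0\le u_s-v\le f-v\le1$,
$$\operatorname{Var}_\mu v\le2\operatorname{Var}_\mu u_s+2\int(u_s-v)^2d\mu\le10D.\qquad\square$$

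### Theorem B

Lemma 2 gives $C_P\le C_T$ and $\Gamma\le2C_T$. Conversely, let $a^2>C_P+2\Gamma$. For $r\ge a$ we have $E(r)\ge2r^2/a^2-\log2\ge r^2/a^2$. Parts 3 and 2 of Theorem C, with $\varphi(u)=u^2$, give $C_T\le Ca^2$. $\square$

## 5. Proof of Theorem A

The metric (1) has the following properties:

- $d(x,y)\ge\max_id_i(x_i,y_i)$;
- $\sum\varphi(d_i/r)>1$ implies $d>r$;
- $\sum\varphi(d_i/r)<1$ implies $d<r$.

By scaling, it suffices to study $\alpha^{\rm hs}_\mu(1)$. Put $C_1=10240$ and $t_0=4C_1$. In Steps 1–4 we assume
$$\alpha_\mu^{\rm hs}(1)\le\delta=e^{-t},\qquad t_0\le t<\infty,\tag{9}$$
and we set $\lambda=t/C_1\ge4$.

We need an elementary bound on sums.

**Lemma 5.** Let $\xi$ be a finite sum of independent centered variables bounded by $1$ in absolute value. Then $\Pr(\xi\ge-\varepsilon)\ge\varepsilon^2/20$ for $0<\varepsilon\le1$.

*Proof.* Let $\sigma^2=\mathbb E\xi^2$. If $\sigma^2\le\varepsilon^2/2$, use Chebyshev's inequality. Otherwise $\mathbb E\xi^4\le3\sigma^4+\sigma^2\le5\sigma^4/\varepsilon^2$, and Hölder's inequality gives
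$$\frac{\sigma^2\varepsilon^2}5\le\frac{\sigma^6}{\mathbb E\xi^4}\le(\mathbb E|\xi|)^2=4(\mathbb E\xi_+)^2\le4\sigma^2\Pr(\xi>0).\qquad\square$$

### Step 1. Sums give a truncated transport inequality

**Lemma 6.** Under (9), the numbers $k_i=k_i(32,\lambda)\ge0$ satisfy $\sum k_i\le1/4$.

*Proof.* Suppose not, and let $c_i=\varphi(d_i/32)\wedge1$. We can choose $\nu_i$ so that the numbers $\tau_i=\mathcal T_{c_i}(\nu_i,\mu_i)\le1$ satisfy
$$H(\nu_i|\mu_i)\le\lambda\tau_i,\qquad\sum_i\tau_i>1/4.$$
Take a minimal set $I$ with $\sum_I\tau_i>1/4$. Then $\sum_I\tau_i\le5/4$. Replace $\nu_i$ by $\mu_i$ for $i\notin I$. The product $\nu=\bigotimes\nu_i$ satisfies $H(\nu|\mu)\le5\lambda/4$.

By (5) there are functions $0\le f_i\le1$ such that $h_i=Q_{c_i}f_i$ satisfy
$$\sum_{i\in I}\Big(\int h_i\,d\nu_i-\int f_i\,d\mu_i\Big)>\frac14.$$
Let $g_i=Q_{\varphi(d_i/16)}f_i$. Put $f(x)=\sum_If_i(x_i)$, and define $g$ and $h$ in the same way. Set
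$$a=\int f\,d\mu+\tfrac1{16},\qquad b=\int h\,d\nu-\tfrac1{16},\qquad A=\{f\le a\},\qquad B=\{h\ge b\}.$$
Then $b-a>1/8$.

By Lemma 5, $\mu(A)\ge1/5120$ and $\nu(B)\ge1/5120$. Applying (7) to $w=\mathbf 1_B\log(1/\mu(B))$ gives
$$\log\frac1{\mu(B)}\le5120\Big(\frac{5\lambda}4+\log2\Big)\le\frac{3t}4.$$
Thus $\mu(A)>\delta$ and $\mu(B)>\delta$.

Let $m$ be a $\mu$-median of $g$. Either $b-m>1/16$ or $m-a>1/16$. In the first case, let $x\in B$ and $g(y)\le m$. By (6),
$$\sum_i\varphi(d_i(x_i,y_i))\ge16\sum_i\varphi(d_i(x_i,y_i)/16)\ge16\,(h(x)-g(y))>1.$$
So $B$ is at distance at least $1$ from the half-space $\{g\le m\}$, which contradicts (9). In the second case, the same argument shows that $A$ is at distance at least $1$ from the half-space $\{g\ge m\}$. This also contradicts (9). $\square$

### Step 2. Maxima give expansion

**Lemma 7.** Under (9), there are $\delta_i\ge0$ with $\sum\delta_i\le2\delta$ such that
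$$\mu_i(A)\le8\delta\,\mu_i(A_1)+\delta_i\qquad\text{for all }A\subset\Omega_i\text{ with }\mu_i(A_1)\le1/2.$$

*Proof.* Take sets $A^i\subset\Omega_i$ with $b_i=\mu_i((A^i)_1)\le1/2$. Suppose first that a set $J$ of indices has weight $\sum_Jb_i\le1/2$. The half-space
$$\Big\{x:\sum_{i\in J}\mathbf 1_{(A^i)_1}(x_i)\le0\Big\}$$
has measure at least $1/2$. It is at distance at least $1$ from the event that $x_i\in A^i$ for exactly one $i\in J$. This event has measure at least $\frac12\sum_J\mu_i(A^i)$. So (9) gives $\sum_J\mu_i(A^i)\le2\delta$.

Now partition $\{1,\dots,n\}$ into as few sets of weight at most $1/2$ as possible. At most one part has weight at most $1/4$, so there are at most $4\sum b_i+1$ parts. Hence
$$\sum_i\big(\mu_i(A^i)-8\delta b_i\big)\le2\delta.$$
Let $\delta_i$ be the supremum of the $i$-th summand over admissible $A^i$. It is nonnegative because the empty set is admissible. $\square$

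### Step 3. Raising the truncation level

Set
$$N=8(C_1+1),\qquad W=\frac1{1024N\delta},\qquad c_i^*=\varphi(d_i/64)\wedge N.$$
We claim that there are $e_i\ge0$ with $\sum e_i\le1$ such that
$$\mathcal T_{c_i^*}(\nu,\mu_i)\le\frac{H(\nu|\mu_i)}\lambda+e_i\qquad\text{whenever }\nu\le W\mu_i.\tag{10}$$

If such a $\nu$ exists, then $W\ge1$. Let $0\le f\le N$, $c=\varphi(d_i/32)$, $g=Q_cf$ and $h=Q_{c_i^*}f$. Subtract a median of $g$ from all three functions, so that $|f|,|h|\le N$. Since $\lambda\ge1$, Lemma 4 applies with $\beta=1$ and $k=k_i$.

We have $c\le1/4$ at distances less than $1$. So (6) gives
$$\{h>1/2\}_1\subset\{g>1/4\},\qquad\{f<-1/2\}_1\subset\{g<-1/4\}.$$
Both sets on the right have measure at most $1/2$. By Lemma 7, the two tail integrals in Lemma 4 add up to at most
$$NW\big(\mu_i(h>\tfrac12)+\mu_i(f<-\tfrac12)\big)\le NW(8\delta S+2\delta_i)=\frac S{128}+\frac{\delta_i}{512\,\delta}.$$
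The terms containing $S$ cancel again. Since $\mathcal T_{c\wedge1}(\nu,\mu_i)\le H(\nu|\mu_i)/\lambda+k_i$, duality gives (10) with
$$e_i=2k_i+\frac{\delta_i}{512\,\delta}.$$
Lemmas 6 and 7 give $\sum e_i\le1$.

### Step 4. A stopped coupling

Let $\mu(A)\ge1/2$ and $\mu(B)\ge4/W=4096N\delta$. We show that $d(A,B)<64N$.

Put $\nu=\mu(\cdot|B)$, so that $H(\nu|\mu)\le t$. Let $(X,Y)$ be Marton's coupling for the costs $c_i^*$. Define
$$Z_i=\frac{\mu(B\,|\,x_1,\dots,x_i)}{\mu(B)}\le\frac W4,\qquad Z_0=1.$$
The conditional law $\nu_i$ has density $Z_i/Z_{i-1}$ with respect to $\mu_i$.

Call step $i$ *good* if $Z_{i-1}(X)\ge1/4$. This event is determined by the earlier steps, and on it $\nu_i\le W\mu_i$. By (10),
$$\mathbb E\sum_ic_i^*(X_i,Y_i)\mathbf 1_{\{i\text{ good}\}}\le\frac t\lambda+1=\frac N8.\tag{11}$$
Let $\tau$ be the first index with $Z_\tau<1/4$. Then
$$\nu(\tau\le n)=\sum_j\int_{\{\tau=j\}}Z_j\,d\mu\le\frac14.$$

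Thus some step fails to be good with probability at most $1/4$. The sum in (11) is at least $N$ with probability at most $1/8$. Finally, $Y\notin A$ with probability at most $1/2$. These three bounds add up to less than $1$. So there exist $x\in B$ and $y\in A$ with
$$\sum_ic_i^*(x_i,y_i)<N.$$
No term of this sum is truncated. Hence $\sum\varphi(d_i(x_i,y_i)/64)<N$, and convexity gives $d(x,y)<64N$.

We have shown that (9) implies
$$\alpha_\mu(64N)\le4096N\delta.\tag{12}$$

### Conclusion

If $\alpha_\mu^{\rm hs}(1)<e^{-t_0}$, let $\delta$ decrease to $\alpha_\mu^{\rm hs}(1)$ in (12). Otherwise $\alpha_\mu(64N)\le1\le e^{t_0}\alpha_\mu^{\rm hs}(1)$. This proves the second inequality in (2). The first is immediate.

For the upper bound in (3), take any $\lambda$ with $\sum k_i(r/2,\lambda)\le1/4$. Apply Lemma 1 at radius $r/2$, with costs $\varphi(2d_i/r)\wedge1$ and $\beta=1/\lambda$.

For the lower bound, suppose $\Lambda(32)<\infty$ and take $t=t_0+C_1\Lambda(32)$. Then $t/C_1>\Lambda(32)$, so Lemma 6 shows that (9) fails. Hence $\alpha_\mu(1)\ge\alpha^{\rm hs}_\mu(1)>e^{-t_0-C_1\Lambda(32)}$. $\square$

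## 6. Proof of Theorem D

The function $E$ is nondecreasing. It is also superadditive, because $(A_r)_{r'}\subset A_{r+r'}$. Hence $R(js)\le jR(s)$ for integers $j\ge1$. Write
$$M(t)=C_P+\sup_{1\le s\le t}R(s)^2/s.$$

**Upper bound.** Let $a^2>M(t)$. Use the Young function
$$\varphi(u)=\begin{cases}u^2,&u\le\sqrt t,\\2u\sqrt t-t,&u\ge\sqrt t.\end{cases}$$
For $1\le u\le\sqrt t$ we have $E(au)\ge u^2$. For $u\ge\sqrt t$, superadditivity gives $E(4au)\ge\lfloor4u/\sqrt t\rfloor\,t\ge\varphi(u)$. So $(E_{4a})$ holds, and Theorem C gives $(T_b)$ with $b=Ca$.

If $u_i\ge0$ and $\sum u_i^2\ge t$, then $\sum\varphi(u_i)\ge t$: either some $u_i\ge\sqrt t$, or all terms are quadratic. By convexity, $\sum u_i^2\ge4t$ implies $\sum\varphi(u_i)\ge2t$. Apply Lemma 1 with $c_i=\varphi(d/b)/(2t)$, $\beta=1/(2t)$ and $k_i=0$. It gives
$$\alpha_{\mu^{\otimes n}}(4b\sqrt t)\le2e^{-2t}\le e^{-t}\qquad\text{for all }n.$$
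Thus $r_\infty(t)^2\le CtM(t)$.

**Lower bound for $t\ge t_0$.** Let $r>r_\infty(t)$ and $\lambda=t/C_1$. Apply Lemma 6 to $n$ identical factors, with $\varphi(u)=u^2$ and distances divided by $r$. It gives $nk_1(32r,\lambda)\le1/4$ for every $n$. So $k_1(32r,\lambda)=0$, which means
$$\mathcal T_{(d^2/b^2)\wedge\lambda}(\nu,\mu)\le H(\nu|\mu)\quad\text{for all }\nu,\qquad\text{where } b^2=\frac{(32r)^2}\lambda\le\frac{Cr^2}t.$$
Lemma 2 gives $C_P\le b^2$. It also gives $E(2b\sqrt s)\ge2s-\log2\ge s$ for $1\le s\le\lambda/4$. So $R(s)\le2b\sqrt s$ in this range. For $\lambda/4\le s\le t$,
$$R(s)\le R(t)\le4C_1R(\lambda/4)\le8C_1b\sqrt s.$$
Hence $tM(t)\le Cr^2$.

**Lower bound for $1\le t\le t_0$.** We use the main theorem of [GRS4] in the following form: if $\alpha_{\mu^{\otimes n}}(r)\le1/e$ for all $n$, then $C_P\le Cr^2$. It remains to show that $M(t_0)\le C\,C_P$.

Let $\mu(A_\rho)\le1/2$ and $f=(1-d(\cdot,A)/\rho)_+$. Then $\operatorname{Var}_\mu f\ge\mu(A)/2$ and $|\nabla^-f|\le\rho^{-1}\mathbf 1_{A_\rho}$. The Poincaré inequality gives $\mu(A)\le2C_P\rho^{-2}\mu(A_\rho)$. Thus $R(1)\le3\sqrt{C_P}$, and $R(s)\le3\lceil s\rceil\sqrt{C_P}$ for all $s\ge1$. $\square$

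## 7. Two consequences

**Corollary 8 (intermediate rates).** For $1\le q\le2$ the following are equivalent, with positive constants depending on $\mu$ and $q$.

1. $\sup_n\alpha_{\mu^{\otimes n}}(r)\le Ke^{-\kappa r^q}$ for all $r$, in the $\ell_2$-metric.
2. $C_P<\infty$, and $E(r)\ge\kappa'r^q$ for all large $r$.
3. $\mathcal T_{\min(d^2,d^q)}(\nu,\mu)\le K'H(\nu|\mu)$ for all $\nu$.

*Proof.* Statement 1 says that $r_\infty(t)=O(t^{1/q})$ on $[1,\infty)$. Statement 2 says that $C_P<\infty$ and $R(t)=O(t^{1/q})$ on $[1,\infty)$. These are equivalent by Theorem D.

For the equivalence of 2 and 3, apply Theorem C with $\varphi(u)=u^2$ on $[0,1]$ and $\varphi(u)=1+\frac2q(u^q-1)$ for $u\ge1$. This function is comparable to $\min(u^2,u^q)$. $\square$

Statement 3 tensorizes to the two-level concentration studied in [G1]. So ordinary dimension-free concentration at an intermediate rate always improves itself to two-level concentration. In Euclidean space, two-level concentration was derived from the Latała–Oleszkiewicz inequality in [BS].

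**Corollary 9 (perturbations).** Let $\tilde\mu=e^w\mu$ be a probability measure.

1. Let $\varphi$ be any Young function. If $\mu$ satisfies $(T_a)$ and $\sup w-\inf w\le b$, then $\tilde\mu$ satisfies $(T_{Ce^{3b}a})$.
2. Let $\gamma>0$ with $\Gamma(\mu)\le\gamma$. If $|w(x)-w(y)|\le b+d(x,y)^2/(2\gamma)$ for all $x,y$, then
$$C_T(\tilde\mu)\le C\big(C_P(\tilde\mu)+(1+b)\gamma\big).$$

Part 1 removes the doubling assumption on the cost made in [GRS2]. Part 2 allows unbounded $w$. In particular, a log-Lipschitz perturbation of a $\mathbf T_2$ measure satisfies $\mathbf T_2$ if and only if it satisfies the Poincaré inequality.

*Proof.* Let $\omega(\rho)=\sup_{d(x,y)<\rho}|w(x)-w(y)|$, and let $\tilde E$ be the expansion exponent of $\tilde\mu$. We first show that
$$\tilde E(2\rho)\ge E(\rho)-\omega(\rho)-\log2.\tag{13}$$
If $\mu(A_\rho)\le1/2$, apply the definition of $E$ to the sets $A\cap\{e^w>s\}$ and integrate over $s>0$. This gives
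$$\tilde\mu(A)\le e^{\omega(\rho)-E(\rho)}\tilde\mu(A_\rho).\tag{14}$$
Now let $\tilde\mu(A_{2\rho})\le1/2$ and $B=(A_{2\rho})^c$. The sets $A_\rho$ and $B_\rho$ are disjoint, so (14) applies to $A$ or to $B$. If it applies to $A$, it gives the bound required for (13). If it applies to $B$, then $1/2\le e^{\omega(\rho)-E(\rho)}$, and the right side of (13) is nonpositive. This proves (13).

For part 1, put $a'=8(2+b)a$. By Theorem C, $\mu$ satisfies $(E_{4a})$ and $(V_{a',4})$. By (13) and convexity of $\varphi$, $\tilde\mu$ satisfies $(E_{a'})$. Since $f-Qf\ge0$, comparison of densities shows that $\tilde\mu$ satisfies $(V_{a',4e^b})$. Part 2 of Theorem C gives the claim.

For part 2, (13) gives $\tilde E(r)\ge r^2/(8\gamma)-b-\log4$. Since $\tilde E\ge0$,
$$\tilde E(r)\ge\frac{\tilde E(r)}{2+2b}\ge\frac{r^2}{16(1+b)\gamma}-\log2.$$
So $\Gamma(\tilde\mu)\le16(1+b)\gamma$, and Theorem B applies. $\square$
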